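# Point schemes of Auslander–Cohen–Macaulay quantum projectivizations stabilize

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal B=T(\mathcal E)/\mathcal I$ be a graded bimodule algebra on a scheme $X$, and let $\Gamma_n$ be the scheme of its truncated point modules of length $n+1$. Nyman [N] gave sufficient conditions for the inverse system $\{\Gamma_n\}$ to be eventually constant, and verified them for quantum ruled surfaces. His conditions require knowing in advance that certain truncation maps are injective.

### Previous results

- For noncommutative $\mathbb P^1$-bundles, Van den Bergh [V] proved that the point functor is represented by $\mathbb P_{X^2}(\mathcal E)$, and resolved the point modules.
- When $X$ is a point, stabilization is known for regular algebras of dimension three [ATV], and for quadratic Auslander regular Cohen–Macaulay algebras with Hilbert series $(1-t)^{-4}$ [SV]. Minaki [M] recently gave explicit bounds for enveloping algebras of color Lie algebras.
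- Artin, Tate and Van den Bergh asked whether $\{\Gamma_n\}$ stabilizes for every noetherian algebra [ATV, Question 3.16]. It does not [R, KRS].
- The best general theorem is due to Artin and Zhang [AZ, §E4]. It gives stabilization, and projectivity of the graded Hilbert schemes, for algebras that are *strongly noetherian*, meaning noetherian after every commutative noetherian base change. Chan and Nyman [CN] extended this theory to bimodule algebras and proved that noncommutative $\mathbb P^1$-bundles are strongly noetherian.

The strong noetherian property has so far had to be assumed or checked separately, even for algebras known to be Auslander regular and Cohen–Macaulay (see, for example, [ZZ]). We prove that it follows from these homological conditions, in every rank and over a smooth projective base of any dimension.

### Setting

Let $k$ be algebraically closed and let $X$ be a smooth projective $k$-scheme. Let $\mathcal B=\bigoplus_{n\ge0}\mathcal B_n$ be a bimodule algebra with $\mathcal B_0=\mathcal O_X$ and each $\mathcal B_n$ coherent and locally free on both sides. Modules are graded, and are right modules unless otherwise stated.

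For a commutative $k$-algebra $R$, a $\mathcal B_R$-module is a $\mathcal B$-module with an $R$-action. It is *standard* if it is a finite sum of modules $\mathcal V\otimes\mathcal B_R(a)$, with $\mathcal V$ a vector bundle on $X$. It is *finite* if it is a quotient of a standard module. We call $\mathcal B_R$ noetherian if its finite modules are noetherian.

Put $(\mathcal V\otimes\mathcal B_R(a))^\vee=\mathcal B_R(-a)\otimes\mathcal V^\vee$. For a standard resolution $F\to M$, put
$$E^i(M)=H^i(F^\vee),\qquad j(M)=\inf\{i:E^i(M)\ne0\}.$$
When $X$ is a point, these are $\operatorname{Ext}^i(M,\mathcal B_R)$ and the usual grade.

**Definition.** The algebra $\mathcal B$ is *Auslander–Cohen–Macaulay* if it is noetherian on both sides and there are an integer $d$, a number $\varepsilon>0$ and a line bundle $\mathcal L$ on $X$ such that:

**(G)** Every finite left or right module $M$ has $E^i(M)=0$ for $i>d$, and $j(E^iM)\ge i$ for all $i$.

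**(CM)** Every nonzero finite right module $M$ satisfies
$$h_M(n):=\sum_{i\le n}\chi(X,M_i\otimes\mathcal L^{n})\ \sim\ e(M)\,n^{d-j(M)}\qquad(n\to\infty)$$
for some $e(M)\ge\varepsilon$.

Fix an ample bundle on $X$, a finite module $F$ and a sequence of polynomials $\Phi=(\Phi_i)_{i\in\mathbb Z}$. Let $Q_n$ be the functor of flat families of quotients of $F/F_{>n}$ whose $i$-th component has Hilbert polynomial $\Phi_i$ for $i\le n$. If $\mathcal B$ is generated in degree one, then taking $F=\mathcal O_X\otimes\mathcal B$, with $\Phi_i=1$ for $i\ge0$ and $\Phi_i=0$ otherwise, gives $Q_n=\Gamma_n$.

### Results

**Theorem A.** *Let $\mathcal B$ be Auslander–Cohen–Macaulay.*

1. *$\mathcal B_R$ is right noetherian for every commutative noetherian $k$-algebra $R$.*
2. *If $R$ is moreover a domain, every finite $\mathcal B_R$-module becomes $R$-flat after inverting one nonzero element of $R$.*
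3. *For all $F$ and $\Phi$, the $Q_n$ are projective schemes, and $Q_{n+1}\to Q_n$ is an isomorphism for $n\gg0$.*

*In particular, if $\mathcal B$ is generated in degree one, then $\{\Gamma_n\}$ is eventually constant for $\mathcal B$ and for all its graded quotient algebras. Their point functors are therefore represented by projective schemes.*

**Theorem B.** *Over any field, every connected graded Auslander regular Cohen–Macaulay algebra is strongly noetherian. If it is generated in degree one, its truncated point schemes stabilize.*

**Proposition C.** *The algebra of any quantum ruled surface over a smooth projective curve is Auslander–Cohen–Macaulay, with $d=3$.*

To my knowledge, Theorems A and B are new. Theorem B answers the question of Artin, Tate and Van den Bergh for Auslander regular Cohen–Macaulay algebras of every dimension. By Proposition C, Theorem A contains Nyman's stabilization theorem for ruled surfaces over projective curves. We do not obtain an effective bound for the stabilization index.

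The main step is generic flatness. Duality shows that, after a reduction, each non-flat point of a family over $\mathbb A^m$ contributes a Tor module of large dimension. If such points were dense, a complete intersection of forms of degree $a$ could be passed through about $a^m/m!$ of them. A multiplicity estimate leaves room for only $O(a^{m-1})$.

## 2. Duality and base change

In §§2–5, $\mathcal B$ is Auslander–Cohen–Macaulay. Put $\dim M=d-j(M)$. By (CM), $\dim M\le c$ if and only if $h_M=O(n^c)$. Since $h_M$ is additive and leading coefficients are positive, the modules of dimension at most $c$ form a Serre subcategory. On it,
$$e_c(M)=\lim_{n\to\infty} h_M(n)/n^c$$
is additive and nonnegative, and $e_c(M)\ge\varepsilon$ when $\dim M=c$.

By the Hilbert basis theorem [AZ, B5.2], $\mathcal B_R$ is noetherian if $R$ is finitely generated over $k$. If $R$ is also a domain, the $R$-torsion of a finite module is therefore killed by one nonzero element. *Shrinking* $R$ means inverting a nonzero element.

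### The functors $E^i$

The operation $(-)^\vee$ is an anti-equivalence between standard right and standard left modules. Indeed, the maps $\mathcal V\otimes\mathcal B_R(a)\to\mathcal W\otimes\mathcal B_R(b)$, and the maps between their duals, are both given by
$$H^0\big(X\times X,\mathcal B_{b-a}\otimes(\mathcal W\boxtimes\mathcal V^\vee)\big)\otimes_kR .$$

Induction from $\mathcal O_X$ to $\mathcal B_R$ is exact, so $\operatorname{Ext}^i(\mathcal V\otimes\mathcal B_R(a),N)=H^i(X,\mathcal V^\vee\otimes N_{-a})$. Let $u:U\to X$ be an affine open subset. The support of each $\mathcal B_l$ over $U$ is affine, so standard modules have no higher Ext into $u_*\mathcal O_U\otimes\mathcal B_R(n)$. Hence
$$\Gamma(U,E^i(M)_n)=\operatorname{Ext}^i\big(M,\,u_*\mathcal O_U\otimes\mathcal B_R(n)\big).\tag{1}$$
Thus the $E^i$ are independent of the resolution and have long exact sequences. They commute with flat base change.

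**Lemma 1.** *For a finite $\mathcal B$-module $M$ there is a convergent spectral sequence with $E_2^{p,-q}=E^pE^q(M)$ and abutment $M$ in degree zero. If $M\neq0$ and $g=j(M)$, there is a map $M\to E^gE^g(M)$ whose kernel and cokernel have dimension less than $\dim M$.*

*Proof.* This is the usual double-Ext argument; compare [L]. Let $F\to M$ be a standard resolution. Choose a quasi-isomorphism $P\to F^\vee$, with $P$ a bounded above complex of standard left modules. Its cone is an acyclic complex of standard modules. The dual of the cone is acyclic, because each of its cohomology modules is $E^{d+1}$ of a module of cycles. So $F\to P^\vee$ is a quasi-isomorphism, which gives the spectral sequence. So far we have used only noetherianity and $E^{>d}=0$.

The terms with $q<g$ vanish, so there is an edge map $M\to E^gE^g(M)$. Its kernel and cokernel are filtered by subquotients of modules $E^pE^q(M)$ with $p>g$. By (G), these have dimension less than $d-g$. ∎

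The next lemma is a version of the Peskine–Szpiro acyclicity lemma.

**Lemma 2.** *Let $0\to P^0\to P^1\to\cdots$ be a complex of standard $\mathcal B$-modules whose first nonzero cohomology module is $H=H^q$. Then $j(H)\le q$.*

*Proof.* Suppose $j(H)>q$. Apply (1) to the Čech resolution of a vector bundle on a trivializing affine cover. This gives $\operatorname{Ext}^i(H,P)=0$ for $i\le q$ and every standard $P$. The module $C=\operatorname{coker}(P^{q-1}\to P^q)$ has a standard resolution of length $q$, so $\operatorname{Hom}(H,C)=0$. But $0\ne H\subset C$. ∎

### Specialization

Let $R$ be a finitely generated $k$-domain and $M$ a finite $\mathcal B_R$-module. For a closed point $s$, write $M|_s=M\otimes_Rk(s)$. By the local flatness criterion and properness of $X$, the module $M$ is flat at $s$ exactly when $\operatorname{Tor}_1^R(M,k(s))=0$. In that case each $M_i$ has the same Hilbert polynomials at $s$ as at the generic point.

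If $R$ is smooth of dimension $m$ and $F\to M$ is a standard resolution, there is a spectral sequence
$$\operatorname{Tor}^R_p(E^q(M),k(s))\Longrightarrow H^{q-p}(F^\vee|_s),\qquad 0\le p\le m.\tag{2}$$

**Lemma 3** (compare [AP, §3.5]). *Any finite list of finite left or right $\mathcal B_R$-modules is simultaneously flat at some closed point.*

*Proof.* Use induction on $\dim R$, the case of dimension zero being trivial. Shrink so that $R$ is smooth and the modules are torsion-free. Choose a height one prime, and shrink around it so that it equals $xR$. For $s\in\operatorname{Spec}R/x$ we have
$$\operatorname{Tor}_1^R(M,k(s))=\operatorname{Tor}_1^{R/x}(M/xM,k(s)).$$
Now apply the inductive hypothesis to $R/x$. ∎

**Lemma 4.** *For every field $K\supset k$, the algebra $\mathcal B_K$ is noetherian and satisfies* (G) *and* (CM) *with the same $d,\varepsilon,\mathcal L$.*

*Proof.* For rings, the noetherian assertion is de Jong's theorem [ASZ, Theorem 5.1]. In general, since $k$ is algebraically closed, $K$ has a valuation ring $V\supset k$ with residue field $k$. Let $F$ be standard and let $N\subset F_K$ be a submodule. By the valuative criterion for Grothendieck's Quot schemes, each component of $F_V/(N\cap F_V)$ is finitely presented and $V$-flat. So the image $\bar N\subset F$ of $N\cap F_V$ has the same Hilbert polynomials as $N$. Thus $N\mapsto\bar N$ preserves strict inclusions, and $F_K$ is noetherian. The same argument applies on the left.

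A finite $\mathcal B_K$-module is now finitely presented. It therefore equals $M_K=M\otimes_RK$ for a smooth finitely generated subalgebra $R\subset K$ and a finite $\mathcal B_R$-module $M$. Fix any finite range of indices $i,p$. Choose $s$ at which $M$ and sufficiently many of the modules $E^iM$ and $E^pE^iM$ are flat. By (2), in the chosen range,
$$E^i(M)|_s=E^i(M|_s),\qquad E^pE^i(M)|_s=E^pE^i(M|_s).$$
Each of these modules vanishes exactly when the corresponding module for $M_K$ does. Also $h_{M_K}=h_{M|_s}$. So (G) and (CM) pass from $M|_s$ to $M_K$. ∎

For a finite module $M$ over a domain $R$, we can now define its *generic dimension* $\operatorname{gdim}M=\dim(M\otimes_R\operatorname{Frac}R)$.

## 3. Counting non-flat points

Let $S=k[x_0,\dots,x_m]$. We consider finite $\mathcal B_S$-modules $W=\bigoplus_bW^b$ with a second grading, in which each $x_i$ has degree one. Each $W^b$ is a finite $\mathcal B$-module. Write
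$$H_b=h_{W^b},\qquad \tau H_b=H_{b-1},\qquad \Delta=1-\tau.$$

**Proposition 5.** *Suppose $W$ is $S$-torsion-free and $\operatorname{gdim}W\le c$, where $c\ge0$. For each sufficiently large $b$ and each $0\le r\le m$,*
$$\Delta^rH_b(n)=O(n^{c+m-r})\qquad(n\to\infty).$$

*Proof.* We use induction on $m$, over all algebraically closed extensions of $k$ at once, as Lemma 4 permits. If $m=0$, then $W\otimes_Sk(x_0)\cong W^b\otimes_kk(x_0)$ for $b\gg0$, and the claim is clear. Let $m\ge1$.

*The case $r\ge1$.* We restrict to the generic hyperplane. Put
$$K=\overline{k(u_0,\dots,u_m)},\qquad l=\sum u_ix_i,\qquad S'=K[x_0,\dots,x_m]/(l).$$
Each $S'[x_i^{-1}]$ is flat over $S$, as one sees by solving $l=0$ for $u_i$. Hence $W\otimes_SS'=W_K/lW_K$ becomes $S'$-torsion-free after inverting any $x_i$. Its torsion submodule is finite, so it vanishes for $b\gg0$.

The torsion-free quotient $W'$ has generic dimension at most $c$. Since $l$ is injective on $W_K$, we have $h_{(W')^b}=\Delta H_b$ for $b\gg0$. The inductive hypothesis for $W'$ gives the claim.

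*The case $r=0$.* Put $g=d-c$. We must show that $E^i(W^b)=0$ for $i<g-m$ and $b\gg0$.

The modules $E^q(W)$ with $q<g$ are $S$-torsion, so a nonzero form $f$ kills them all. Let $F\to W$ be a bigraded standard resolution, and let $S^*$ be the graded $k$-dual of $S$. Then $F^b$ is a standard resolution of $W^b$, and
$$(F^b)^\vee=(F^\vee\otimes_SS^*)^{-b},$$
compatibly with multiplication by forms.

The extended Čech complex on $x_0,\dots,x_m$ gives a flat resolution of $S^*$ of length $m+1$, whose leftmost term is $S(-m-1)$. We obtain an $S$-linear spectral sequence
$$\operatorname{Tor}_p^S(E^q(W),S^*)^{-b}\Longrightarrow E^{q-p}(W^b),\qquad0\le p\le m+1.$$

Fix $i<g-m$ and consider the terms with $q-p=i$. The term with $p=m+1$ embeds in $E^q(W)^{-b-m-1}$, which is zero for $b\gg0$. The other $m+1$ terms have $q<g$, so $f$ kills them. Therefore, for $b\gg0$, the injection
$$f^{m+1}:W^b\to W^{b'},\qquad b'=b+(m+1)\deg f,$$
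induces the zero map $E^i(W^{b'})\to E^i(W^b)$.

Let $C$ be the cokernel of this injection. By the case $r=1$, we have $h_C=H_{b'}-H_b=O(n^{c+m-1})$. So $j(C)\ge g-m+1$, and $E^{i+1}(C)=0$. The zero map $E^i(W^{b'})\to E^i(W^b)$ is thus surjective, and $E^i(W^b)=0$. ∎

**Proposition 6.** *Let $R=k[t_1,\dots,t_m]$, and let $M$ be a finite $R$-torsion-free $\mathcal B_R$-module with $\operatorname{gdim}M\le c$, where $c\geq 0$. For $1\le p\le m$, let $\Sigma$ be the set of closed points $s$ such that*
$$\operatorname{Tor}^R_i(M,k(s))=0\ \text{ for } i>p,\qquad \dim\operatorname{Tor}^R_p(M,k(s))\ge c+p.$$
*Then $\Sigma$ is not Zariski dense in $\mathbb A^m$.*

*Proof.* Choose a finite $\mathcal B$-submodule $M'\subset M$ that generates $M$ over $R$, and set $W^b=R_{\le b}M'$. Let $x_0$ act by inclusion and $x_i$ by $t_i$. Then $W$ satisfies the hypotheses of Proposition 5, and $M=\varinjlim W^b$.

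Put $r=m-p$. Proposition 5, applied with $r$ and with $r+1\le m$, shows that
$$\gamma=\limsup_{n\to\infty}\ \Delta^rH_b(n)/n^{c+p}$$
is finite and independent of $b\gg0$.

Suppose that $\Sigma$ is dense, and fix $a\ge1$.

*Step 1: choosing points.* By density, there is a set $Z\subset\Sigma$ for which evaluation $S_{a-1}\to k^Z$ is bijective. Thus $|Z|=\binom{a-1+m}{m}$.

Let $I\subset S_a$ be the space of forms vanishing on $Z$. Its zero set in $\mathbb P^m$ is exactly $Z$. Indeed, let $(q_s)_{s\in Z}$ be the Lagrange basis of $S_{a-1}$, and let $y\notin Z$. Some $q_s$ is nonzero at $y$. Its product with a linear form vanishing at $s$ but not at $y$ lies in $I$ and is nonzero at $y$.

*Step 2: choosing forms.* We construct $f_1,\dots,f_r\in I$ such that $f_i$ is injective on $W/(f_1,\dots,f_{i-1})W$ in all large degrees $b$.

Suppose $f_1,\dots,f_i$ have been chosen. Their dehomogenizations, denoted by the same letters, act successively injectively on $M$ and its quotients, and they lie in $\mathfrak m_s$ for each $s\in Z$. Rees's lemma and self-duality of the Koszul complex of $\mathfrak m_s$ give isomorphisms of $\mathcal B$-modules
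$$\operatorname{Hom}_R\big(k(s),M/(f_1,\dots,f_i)M\big)\cong\operatorname{Ext}^i_R(k(s),M)\cong\operatorname{Tor}^R_{m-i}(M,k(s)).\tag{3}$$

Let $i<r$ and $Y=W/(f_1,\dots,f_i)W$. Call a homogeneous prime of $S$ *associated* to $Y$ if it is the annihilator of a nonzero bigraded submodule. Maximal annihilators are prime. So the noetherian module $Y$ has a finite filtration in which each factor has a prime annihilator shared by all its nonzero bigraded submodules. As in commutative algebra, it follows that there are finitely many associated primes, and that a form outside all the relevant ones is injective on $Y$ in large degrees $b$.

By Step 1, a relevant associated prime containing $I$ would be the ideal of some $s\in Z$. Since $x_0$ is not in that ideal, the left side of (3) would then be nonzero. This is impossible because $m-i>p$. As $k$ is infinite, we can choose $f_{i+1}\in I$ outside all relevant associated primes.

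*Step 3: comparing multiplicities.* Put $\overline W=W/(f_1,\dots,f_r)W$. For $b\gg0$,
$$h_{\overline W^b}=(1-\tau^a)^rH_b=(1+\tau+\dots+\tau^{a-1})^r\Delta^rH_b.$$
Hence $\dim\overline W^b\le c+p$ and $e_{c+p}(\overline W^b)\le\gamma a^r$.

By (3), the module $M/(f_1,\dots,f_r)M=\varinjlim\overline W^b$ contains $T_s=\operatorname{Tor}_p^R(M,k(s))$ for each $s\in Z$. The sum of the $T_s$ is direct, because they are killed by distinct maximal ideals. This sum is a finite $\mathcal B$-module, so it is a subquotient of $\overline W^b$ for $b\gg0$. Each $T_s$ therefore has dimension exactly $c+p$, and
$$\varepsilon\binom{a-1+m}{m}\le\sum_{s\in Z}e_{c+p}(T_s)\le\gamma a^{m-p}.$$
Since $\gamma$ is independent of $a$ and $p\ge1$, this fails for large $a$. ∎

## 4. Generic flatness

**Theorem 7.** *Let $R$ be a finitely generated $k$-domain. Every finite $\mathcal B_R$-module $M$ becomes flat after shrinking $R$.*

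*Proof.* By separable Noether normalization, after shrinking, $R$ is finite étale over a principal localization $R_0$ of $k[t_1,\dots,t_m]$. An $R$-module that is flat over $R_0$ is then flat over $R$. So we may assume $R=R_0$.

Use induction on $c=\operatorname{gdim}M$. If $c=-\infty$, then $M$ vanishes after shrinking. Otherwise put
$$g=d-c,\qquad N=E^g(M),\qquad M'=E^g(N).$$

Apply Lemma 1 over $\operatorname{Frac}R$, where its proof holds by Lemma 4. After shrinking, we get a map $M\to M'$ whose kernel and cokernel have generic dimension less than $c$. By induction we may assume both are flat. If $M'$ is flat, then so is the image of this map, and hence so is $M$. It therefore suffices to treat $M'$.

By (G) over $\operatorname{Frac}R$, the module $E^q(N)$ is torsion for $q<g$, and it has generic dimension at most $d-q$ for all $q$. Using induction and shrinking again, we may assume that:

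- $E^q(N)=0$ for $q<g$;
- $E^g(N)=M'$ is torsion-free;
- $E^q(N)$ is flat for $g<q\le g+m$.

Let $P\to N$ be a standard resolution. At every closed point $s$, the spectral sequence (2) now gives
$$H^{g-i}(P^\vee|_s)\cong\operatorname{Tor}^R_i(M',k(s))\qquad(i\ge1).$$

Suppose $M'$ is not flat at $s$. Let $p\in\{1,\dots,m\}$ be the largest index with $\operatorname{Tor}_p^R(M',k(s))\ne0$. This module is the first nonzero cohomology of $P^\vee|_s$, and it occurs in degree $g-p$. By Lemma 2, its dimension is at least $c+p$.

Write $M'$ as the localization of a finite torsion-free $\mathcal B_{k[t_1,\dots,t_m]}$-module. By Proposition 6, for each $p$ the points $s$ just described lie in a proper closed subset. Removing these $m$ subsets makes $M'$ flat. ∎

## 5. Proof of Theorem A

We use only Theorem 7 and the noetherianity of $\mathcal B_K$ for fields $K$.

### Parts 1 and 2

A finitely presented module over any $k$-domain $R$ descends to a finitely generated subalgebra. So Theorem 7 holds for such modules, and part 2 follows from part 1.

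For part 1, by noetherian induction we may assume that $\mathcal B_{R/J}$ is right noetherian for every ideal $J\ne0$. Let $F$ be a standard $\mathcal B_R$-module. If $xy=0$ with $x,y\in R$ nonzero, then $F/xF$ and $xF$ are noetherian, and so is $F$. We may thus assume that $R$ is a domain, with fraction field $K$.

Let $N\subset F$ be a submodule. Choose a finite $N'\subset N$ with $N'_K=N_K$. The module $M=F/N'$ is finitely presented, so $M[1/f]$ is flat for some $f\ne0$. Hence
$$N/N'\subset T:=\bigcup_i(0:_Mf^i).$$

The images of the modules $(0:_Mf^i)$ in the noetherian module $M/fM$ stabilize, say at $i=r\geq 1$. Then $T=(0:_Mf^r)+fT$, and iterating gives $T=(0:_Mf^r)+f^iT$ for all $i$. Each component $T_n$ is coherent on $X_R$, so it is killed by a power of $f$. Thus $f^rT=0$, and consequently $T\cap f^rM=0$.

So $T$ embeds in the noetherian module $M/f^rM$. It follows that $N/N'$, and hence $N$, is finite.

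### Part 3

This deduction follows the method of [AZ, §E4].

Inside the finite product $\prod_{i\le n}\operatorname{Quot}(F_i,\Phi_i)$, with universal kernels $N_i$, the functor $Q_n$ is defined by the vanishing of the maps $N_i\otimes\mathcal B_{l-i}\to F_l/N_l$ for $i<l\le n$. Their targets are flat with proper support, so this is a closed condition. Hence $Q_n$ is a projective scheme.

On $Q_n$, let $M^{(n)}$ be the quotient of $F$ by the submodule generated by the $N_i$ with $i\le n$. Let $C_n\subset Q_n$ be the set of points where the fibre of $M^{(n)}$ does not have Hilbert polynomials $\Phi$ in all degrees. By Theorem 7 and noetherian induction, $C_n$ is constructible.

Truncation maps $C_{n+1}$ into $C_n$. Indeed, suppose $y\in Q_{n+1}$ maps outside $C_n$. The surjection $M^{(n)}|_y\to M^{(n+1)}|_y$ has kernel generated in degree $n+1$, where both sides have the same Hilbert polynomial. So it is an isomorphism, and $y\notin C_{n+1}$.

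Suppose every $C_n$ is nonempty. By compactness of the constructible topology, there is a compatible sequence of points $y_n\in C_n$. Put $K=\bigcup k(y_n)$. The kernels of the maps $F_K\to M^{(n)}|_{y_n}\otimes_{k(y_n)} K$ form an ascending chain, which stabilizes. The stable quotient has Hilbert polynomials $\Phi$, contradicting $y_n\in C_n$.

So $C_{n_1}=\varnothing$ for some $n_1$. For $n\ge n_1$, the pullback of $M^{(n_1)}/M^{(n_1)}_{>n}$ surjects onto the universal quotient on $Q_n$. This map is an isomorphism on fibres and has flat target, so it is an isomorphism. Thus $Q_n\to Q_{n_1}$ is a proper monomorphism, hence a closed immersion. The resulting descending chain of closed subschemes stabilizes.

For a quotient algebra $\mathcal B/\mathcal J$, take $F=\mathcal O_X\otimes\mathcal B/\mathcal J$. ∎

## 6. Proof of Theorem B

Let $A$ be connected graded, Auslander regular and Cohen–Macaulay over a field $k_0$. Thus $A$ is noetherian of finite global dimension, and on both sides:

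- every submodule of $E^i(M)$ has grade at least $i$, for finite $M$;
- $j(M)+\operatorname{GKdim}M=d:=\operatorname{GKdim}A<\infty$, for finite $M\ne0$.

These conditions imply (G).

Finite free resolutions show that $A$ has Hilbert series $1/\pi(t)$, with $\pi\in\mathbb Z[t]$ and $\pi(0)=1$, and that every finite module has Hilbert series in $\pi^{-1}\mathbb Z[t^{\pm1}]$. Polynomial growth forces the reciprocal roots of $\pi$ into the closed unit disc. By Kronecker's theorem they are all $N$-th roots of unity, for some $N$.

Hence $h_M$ is eventually a nondecreasing, integer-valued quasi-polynomial of period $N$ and degree $\operatorname{GKdim}M$. For $M\neq 0$, its leading coefficient is a positive integer multiple of $1/(d!N^d)$. This proves (CM).

If $k_0$ is algebraically closed, apply Theorem A on both sides, and recall that a graded-noetherian $\mathbb N$-graded ring is noetherian.

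In general let $k=\overline{k_0}$. For a finite extension $k_1/k_0$, we have $A_{k_1}\cong\operatorname{Hom}_A(A_{k_1},A)$. So restriction to $A$ commutes with the $E^i$, and $A_{k_1}$ satisfies the same hypotheses, with the same $\pi$.

We claim that $A_k$ is noetherian. Every finitely presented $A_k$-module has the form $M_k$, with $M$ finite over some $A_{k_1}$. We show that $M_k$ is noetherian by induction on the lexicographically well-ordered pairs $(\dim M,e(M))$. After dividing by the largest submodule of smaller dimension, we may assume that all nonzero submodules of $M$ have dimension $\dim M$. The same then holds for $M_{k_2}$ whenever $k_2/k_1$ is finite, since $M_{k_2}$ is a sum of copies of $M$ over $A_{k_1}$. Every nonzero submodule of $M_k$ contains a nonzero submodule defined over some $k_2$. The quotient by the latter has a smaller pair, so it is noetherian. This proves the claim.

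Conditions (G) and (CM) pass to $A_k$ by flat base change, so §§2–4 apply to $A_k$. We now descend the two facts used in §5.

For any field $K\supset k_0$, the algebra $A_{\overline K}$ is noetherian, and hence so is $A_K$.

Next let $R$ be a finitely generated $k_0$-domain and $M$ a finite $A_R$-module. Let $R'$ be the quotient of $R\otimes_{k_0}k$ by a minimal prime. It is an integral extension of $R$. By Theorem 7, $M\otimes_RR'[1/f']$ is flat for some $f'\ne0$, and $f'$ divides some nonzero $f\in R$. Each $M_n$ then has constant fibre dimension over the domain $R[1/f]$, so it is flat there.

The arguments of §5 therefore apply over $k_0$. ∎

## 7. Proof of Proposition C

Let $X$ be a connected smooth projective curve and $\mathcal B=T(\mathcal E)/(\mathcal Q)$. Here $\mathcal E$ is locally free of rank two, and $\mathcal Q\subset\mathcal E\otimes\mathcal E$ is invertible and nondegenerate, meaning that it induces an isomorphism $\mathcal E^*\otimes\mathcal Q\cong\mathcal E$.

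Van den Bergh [V] proved that $\mathcal B$ is noetherian, that $\mathcal B_n$ is locally free of rank $n+1$, and that
$$0\to\mathcal Q\otimes\mathcal B(-2)\to\mathcal E\otimes\mathcal B(-1)\to\mathcal B\to\mathcal O_X\to0\tag{4}$$
is exact. Nondegeneracy is left-right symmetric, so the mirror statements hold too. Everything below applies on both sides. The argument is modelled on [ATV2, §4].

### Tails

The mirror of (4) computes $\operatorname{Tor}^{\mathcal B}(M,\mathcal O_X)_i$ as the homology of
$$0\to M_{i-2}\otimes\mathcal Q\to M_{i-1}\otimes\mathcal E\to M_i\to0.\tag{5}$$
For finite $M$, this complex is exact when $i\gg0$. For $n\gg0$, the module $M_{\ge n}$ therefore has $\operatorname{Tor}_0=M_n$, $\operatorname{Tor}_1=M_{n-1}\otimes\mathcal Q$ and $\operatorname{Tor}_2=0$. Graded Nakayama gives a resolution
$$0\to M_{n-1}\otimes\mathcal Q\otimes\mathcal B(-n-1)\to M_n\otimes\mathcal B(-n)\to M_{\ge n}\to0.\tag{6}$$
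Call such an $M_{\ge n}$ a *tail*.

A module has *type* $v=0$ if its components are locally free, and type $v=1$ if they are torsion. Every finite module is an iterated extension of tails and single-degree modules of these two types. Let $\ell$ denote rank when $v=0$ and length when $v=1$. By (5), $\ell(M_i)$ is eventually linear in $i$, with some slope $\rho(M)\ge0$.

### Growth

Put $\alpha=\deg(\mathcal O_X\otimes\mathcal E)$. Adjunction gives $\deg(\mathcal O_X\otimes\mathcal E^*)=-\alpha$, so nondegeneracy gives $\deg(\mathcal O_X\otimes\mathcal Q)=\alpha$. For $M$ of type $0$, it follows from (5) that the second difference of $\deg M_i$ is eventually $\alpha\rho(M)$.

Since $\mathcal E$ has rank two on both sides, each component of its support has the same degree over the two factors. So for line bundles $\mathcal A,\mathcal A'$, we have $H^1(\mathcal E\otimes(\mathcal A\boxtimes\mathcal A'^{-1}))=0$ once $\deg\mathcal A-\deg\mathcal A'$ is large enough. Hence there is a constant $\kappa\ge0$ such that every $\mathcal A\otimes\mathcal E$ is a quotient of a sum of line bundles of degree $\deg\mathcal A-\kappa$.

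For $M$ of type $0$, this gives $\deg M_i\ge-(\kappa i+O(1))\operatorname{rk}M_i$. Choose $\mathcal L$ of degree greater than $\kappa$. Then
$$h_M(n)\ge(n-O(1))\sum_{i\le n}\operatorname{rk}M_i.$$

It follows that for every finite $M\ne0$, the function $h_M$ is eventually an integer-valued polynomial with positive leading coefficient. Its degree $\delta(M)$ on the nonzero building blocks of type $v$ is as follows.

| Module | $\delta$ |
|---|---|
| single degree | $1-v$ |
| tail with $\rho=0$ | $2-v$ |
| tail with $\rho>0$ | $3-v$ |

It now suffices to prove that
$$E^i(M)=0\ \text{ unless }\ 3-\delta(M)\le i\le3,\qquad\text{and}\qquad\delta(E^iM)\le3-i.\tag{7}$$
Indeed, the spectral sequence of Lemma 1 then gives $\delta(M)\le\max_i\delta(E^iE^iM)\le3-j(M)$. So $\delta=3-j$, and (G) and (CM) hold with $\varepsilon=1/6$. Property (7) is preserved by extensions, so we check it on the building blocks.

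### Single-degree modules

Tensor (4) with a vector bundle $\mathcal V$ and dualize. By nondegeneracy, the result is, up to shift, the mirror resolution of $\mathcal Q^{-1}\otimes\mathcal V^\vee$. So $\mathcal V$ has only $E^2$ nonzero, and this lies in a single degree. Resolving a torsion sheaf by two vector bundles shows that it has only $E^3$ nonzero, of finite length. This proves (7) for these modules.

### Tails of type $v$

Let $M$ be such a tail. Dualizing (6) shows that only $E^vM$ and $E^{v+1}M$ can be nonzero, and gives an exact sequence
$$0\to E^vM\to\mathcal B(n)\otimes\mathcal F_0\to\mathcal B(n+1)\otimes\mathcal F_1\to E^{v+1}M\to0.\tag{8}$$
Here the $\mathcal F_i$ have type $v$, and $\ell(\mathcal F_0)-\ell(\mathcal F_1)=\rho(M)$. Thus $\delta(E^vM)\le3-v$, and
$$\rho(E^vM)-\rho(E^{v+1}M)=\rho(M).\tag{9}$$

Put $C=E^{v+1}M$. The functor $E^0$ is left exact, and $E^1$ is left exact on modules of type $1$. Applying $E^v$ to the middle map of (8) recovers the injection in (6), so $E^vC=0$.

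Let $C'$ be a tail of $C$, taken modulo $\mathcal O_X$-torsion if $v=0$. The single-degree computation shows that $E^vC'=0$. Then (9) for $C'$ gives $\rho(C)=\rho(C')\le0$. So $\rho(C)=0$, and $\delta(E^{v+1}M)\le2-v$.

It remains to show that $E^vM=0$ when $\rho(M)=0$. In that case $\rho(E^vM)=0$ by (9). By (8),
$$\operatorname{Tor}^{\mathcal B}_1(\mathcal O_X,E^vM)=\operatorname{Tor}^{\mathcal B}_3(\mathcal O_X,C)=0.$$
The mirror of (5) then shows that $i\mapsto\ell((E^vM)_i)$ is convex. This function is zero for $i\ll0$ and has eventual slope zero, so it vanishes identically. Since $E^vM$ has type $v$, it is zero. This proves (7). ∎
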